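\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\St}{\mathcal{S}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\KL}{KL}

\title{Holevo's Bound Determines the Minimax Risk\\ of Convex Quantum Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the minimax risk of estimating a $d$-dimensional quantum state from $n$ copies, for every convex family of states and every seminorm loss, up to a factor polylogarithmic in $d$ and $n$. The best lower bound obtainable from Holevo's theorem is always tight to this accuracy. Equivalently, the risk is given by the entropy numbers of relative entropy balls, which involve a single copy of the state and no measurement. As a corollary, we characterize the error of shadow tomography for every set of observables and at every sample size. Earlier instance-optimal results for general observables required high precision and measurements on few copies at a time. The main step is an extraction theorem: for any $k$-bit property of an unknown state, a measurement on about $n$ copies leaves only about $k/n$ bits of information on that property in each further copy.
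\end{abstract}

\section{Introduction}

Many tasks in quantum statistics have a common form. A state $\rho$ on $\mathbb{C}^d$ is known to lie in a compact convex set $K$. We measure $n$ copies of it and report an estimate, whose error is judged in a seminorm $\|\cdot\|$. The difficulty of the task is the minimax risk
\begin{equation}
R_n=\inf_{\widehat\rho}\ \sup_{\rho\in K}\ \E\|\widehat\rho-\rho\|,
\end{equation}
where the infimum runs over all collective measurements of $\rho^{\otimes n}$ and all estimates based on them.

There is a standard way to bound $R_n$ from below. An adversary draws the state $\rho_X$ from a finite ensemble in $K$ with Holevo information $\chi(X)$. By the theorem of \cite{holevo}, no measurement of $n$ copies reveals more than $n\chi(X)$ nats about $X$. The best bound of this kind is
\begin{equation}\label{eq:rn}
r_n=\sup_{X}\ \inf\big\{\E\|U-\rho_X\| \ :\ I(X;U)\le n\chi(X)\big\},
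\end{equation}
where $U$ ranges over finitely valued random Hermitian matrices, jointly distributed with $X$. This quantity ignores how the information is to be obtained. In particular it ignores that observables fail to commute. We ask how much it loses by doing so.

In classical statistics, entropy bounds of this type are known to give the minimax rate for Hellinger and $L^2$ losses under suitable conditions (\cite{lecam,birge,yangbarron}). Sharp versions for convex constraints are due to \cite{neykov} and \cite{shrotriya}. For a single linear functional on a convex class, \cite{donoholiu} showed that two points suffice. In quantum statistics, matching bounds have been found one problem at a time, most prominently for full tomography (\cite{haah,ow}).

The question is most pressing for \emph{shadow tomography} (\cite{aaronson}), which asks for the expectations of $m$ given observables to accuracy $\varepsilon$. At constant confidence, $O(\log m\sqrt{\log d}/\varepsilon^3)$ copies suffice by \cite{copw}, and $O(\log^2m/\varepsilon^2)$ suffice by \cite{jhl} and \cite{gpstw}. These bounds see only the number of observables. They can be far from the truth for a particular set: for full tomography, $\log m$ is of order $d^2$, and the second bound gives $d^4/\varepsilon^2$ in place of $d^2/\varepsilon^2$. \cite{gpstw} name the lack of a description of the hard instances for a given set of observables as a major obstacle. The closest result is that of \cite{cgz}. They give instance-optimal bounds, but only below an instance-dependent precision threshold and for measurements on a few copies at a time.

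Two difficulties stand in the way of a general answer. First, the Holevo information of one copy can far exceed what a measurement of that copy reveals, as in the locking effect of \cite{locking}. The classical arguments, which condition on one observation after another, are therefore unavailable. Second, for a general seminorm, closeness in the loss and statistical closeness are unrelated, so the tests to be performed depend on the unknown location of the state. We make three contributions:
\begin{enumerate}
\item We prove that for every $K$, every seminorm and every $n$,
\[
r_n\le R_n\le C\,\log(2dn)\,\big(1+\log(n\log 2d)\big)^{12}\,r_n
\]
with an absolute constant $C$. We also show that $r_n$ equals a local entropy number of $K$, up to absolute constants.
\item We prove an extraction theorem for mixtures of i.i.d.\ states. It shows that locking costs only polylogarithmic factors once collective measurements are allowed.
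\item We deduce a two-term formula for the error of shadow tomography, valid for every set of observables and every sample size, together with ensembles that witness it. We also treat convex constraints and known noise channels.
\end{enumerate}

Section \ref{sec:ex} describes three examples. Section \ref{sec:th} develops the general theory, and Section \ref{sec:app} returns to the examples. The appendices contain definitions, supporting lemmas and the longer proofs.

\section{Examples}\label{sec:ex}

\subsection{Shadow Tomography}\label{ex:shadow}
Let $\mathcal F$ be a bounded set of Hermitian matrices, possibly infinite. Take $K$ to be the set of all states and $\|H\|=\sup_{f\in\mathcal F}|\Tr fH|$. Then $R_n$ is the smallest expected uniform error with which the numbers $\Tr f\rho$ can be estimated. Every seminorm arises in this way, so the example includes tomography in any norm.

\subsection{Linear Functionals under Convex Constraints}\label{ex:lin}
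Prior knowledge often takes the form of a convex constraint, such as separability, an energy bound or prescribed marginals. Suppose that the loss depends on $s$ linear functionals of the state, for instance on a reduced state. Then the seminorm has rank at most $s$. The case $s=1$ is the quantum version of the problem of \cite{donoholiu}.

\subsection{Estimation through a Noisy Channel}\label{ex:noise}
Suppose that we receive copies of $\mathcal N(\rho)$ for a known channel $\mathcal N$, but wish to estimate $\rho$. This is a basic model of error mitigation. Lower bounds in that literature rest on the contraction of distinguishability under $\mathcal N$ (\cite{takagi,quek}). It is natural to ask whether such contraction is the only obstruction.

\section{General Theory}\label{sec:th}

\paragraph{Roadmap.} Subsection \ref{ss:bayes} reduces worst-case statements to statements about ensembles. Subsection \ref{ss:gap} shows that an accurate estimate can be assembled from measurements that each make a single convex function predictable. We use this device twice. In Subsection \ref{ss:weighted} it yields a weighted form of shadow tomography, which leads to the extraction theorem of Subsection \ref{ss:extract}. In Subsection \ref{ss:main} it combines with that theorem to give the main result. Subsection \ref{ss:local} restates the answer in terms of local entropy.

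\paragraph{Notation.} Logarithms are natural and $d\ge2$. We write $\St$ for the set of states, $D(\cdot\|\cdot)$ for quantum relative entropy and $\KL$ for its classical version. The trace, Hilbert--Schmidt and operator norms are $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_{\rm op}$. An \emph{effect} is a matrix $0\le P\le I$. The letters $C,c$ denote absolute positive constants, and $a\lesssim b$ means $a\le Cb$.

An \emph{ensemble} is a finitely valued random variable $X$ with states $\rho_X$. A \emph{label} is a finitely valued random variable $Q$, jointly distributed with $X$. Measurements act on fresh copies of $\rho_X$ and have finitely many outcomes. They may be collective, adaptive and randomized, and they have no access to $Q$. Given a record $Y$ of outcomes, set
\[
\chi(Q\,|\,Y)=\E\, D\big(\E[\rho_X|Q,Y]\ \big\|\ \E[\rho_X|Y]\big).
\]
This is the Holevo information about $Q$ in one further copy. We omit $Y$ when it is trivial. Recall that $\chi(X)=\min_\sigma\E D(\rho_X\|\sigma)\le\log d$. We use \eqref{eq:rn} for all real $n>0$. For real $n\ge1$ we abbreviate
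\[
L=\log(2dn),\qquad M=1+\log(n\log 2d),
\]
and note that $\log L\le M$ and $1\le M\le L$.

\subsection{Bayes vs Minimax}\label{ss:bayes}

The following standard reduction is used in the same way by \cite{hw}, \cite{jhl} and \cite{gpstw}.

\begin{lemma}\label{lem:minimax}
Let $\mathcal C\subset\St$ be compact and let $\ell$ be a continuous loss on $\mathcal C\times\mathcal C$. Suppose that every ensemble in $\mathcal C$ admits a $\mathcal C$-valued estimator on $n$ copies with average loss at most $\varepsilon$. Then for every $\varepsilon'>\varepsilon$, one such estimator has expected loss at most $\varepsilon'$ at every $\rho\in\mathcal C$.
\end{lemma}
\begin{proof}
Fix finitely many states and $\varepsilon<\varepsilon''<\varepsilon'$. The risk vectors of all estimators at these states form a convex set. If this set missed $\{v:\max_iv_i<\varepsilon''\}$, a separating hyperplane would give a prior under which every estimator has average loss at least $\varepsilon''$. This contradicts the hypothesis. For fixed $n$ the risk functions are uniformly equicontinuous in $\rho$, so it suffices to apply this to a fine net of $\mathcal C$.
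\end{proof}

\subsection{Jensen Gaps Control the Risk}\label{ss:gap}

Let $\mathcal C\subset\St$ be compact and convex. Let $\ell\ge0$ be continuous and jointly convex on $\mathcal C\times\mathcal C$, with $\ell(\rho,\rho)=0$. For $\sigma\in\mathcal C$ and $\lambda>0$, define
\begin{equation}\label{eq:V}
V_{\sigma,\lambda}(\rho)=\min_{\tau\in\mathcal C}\big\{\ell(\tau,\rho)+D(\tau\|\sigma)/\lambda\big\}.
\end{equation}
The \emph{Jensen gap} of a function $V$ after observing $Y$ is $\E V(\rho_X)-\E V(\E[\rho_X|Y])$.

\begin{lemma}\label{lem:halving}
Let $\alpha,\beta\ge0$. Suppose that for every ensemble in $\mathcal C$ and all $\sigma,\lambda$, some measurement on at most $m$ copies leaves $V_{\sigma,\lambda}$ a Jensen gap of at most $\alpha\,\E V_{\sigma,\lambda}(\rho_X)+\beta$. Fix an ensemble in $\mathcal C$, a number $\lambda_0>0$ and an integer $T\ge1$. Then there are an estimator $\widehat\sigma\in\mathcal C$ on at most $Tm$ copies and a random state $\tau\in\mathcal C$ such that
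\[
\E\,\ell(\tau,\rho_X)+\frac{2^T}{\lambda_0}\,\E D(\tau\|\widehat\sigma)\ \le\ \Phi:=e^{2\alpha T}\Big(\frac{\log d}{\lambda_0}+2T\beta\Big).
\]
\end{lemma}
\begin{proof}
Let $\tau_X$ attain the minimum in \eqref{eq:V} at $\rho_X$, and put $\sigma_Y=\E[\tau_X|Y]$. Joint convexity gives
\[
V_{\sigma,\lambda}(\E[\rho_X|Y])\le\E[\ell(\tau_X,\rho_X)|Y]+D(\sigma_Y\|\sigma)/\lambda .
\]
Moreover $\E D(\tau_X\|\sigma)=\E D(\tau_X\|\sigma_Y)+\E D(\sigma_Y\|\sigma)$. Hence $\E D(\tau_X\|\sigma_Y)/\lambda$ is at most the Jensen gap.

Now start from $\sigma_0=\E\rho_X$ and let $\lambda_t=2^{-t}\lambda_0$. In round $t=0,\dots,T-1$, apply the hypothesis to the current posterior and to $V_t=V_{\sigma_t,\lambda_t}$. Let $\tau_t$ be the minimizer for $V_t$ at $\rho_X$, and let $\sigma_{t+1}$ be its posterior mean after the round. Write $\Phi_t=\E V_t(\rho_X)$, so that $\Phi_0\le(\log d)/\lambda_0$. Using $\tau_t$ as a candidate in $V_{t+1}$,
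\[
\Phi_{t+1}\le\E\,\ell(\tau_t,\rho_X)+2\,\E D(\tau_t\|\sigma_{t+1})/\lambda_t\le\Phi_t+2(\alpha\Phi_t+\beta).
\]
Thus $\Phi_T\le\Phi$. Take $\widehat\sigma=\sigma_T$ and $\tau=\tau_T$.
\end{proof}

Relative entropy is a familiar potential in the online learning of states (\cite{online}). Here its weight in \eqref{eq:V} doubles in each round while the errors only add, so a logarithmic number of rounds suffices.

\subsection{Weighted Shadow Tomography}\label{ss:weighted}

Let $(P_q)$ be finitely many effects, let $w$ be a probability vector on their indices, and write $p_q(\rho)=\Tr P_q\rho$. We measure errors by
\begin{equation}\label{eq:lw}
\ell_w(\tau,\rho)=\sup_{\nu\ll w}\ \frac{\sum_q\nu_q\big(\sqrt{p_q(\tau)}-\sqrt{p_q(\rho)}\big)^2}{1+\KL(\nu\|w)} .
\end{equation}
An adversary $\nu$ may concentrate on the effects that are estimated worst, but pays for doing so, as in PAC-Bayesian bounds (\cite{mcallester}). The function $\ell_w$ is continuous, jointly convex and at most $1$. Its square root is a pseudometric.

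\begin{theorem}[Weighted Shadow Tomography]\label{thm:weighted}
For all $b\ge1$ and $0<\eta\le1/2$, there is an estimator $\widehat\tau\in\St$ on at most $Cb\,(1+\log(b\log2d))^4\log(1/\eta)$ copies such that
\[
\mathbb P_\rho\big(\ell_w(\widehat\tau,\rho)>1/b\big)\le\eta\qquad\text{for all }\rho\in\St .
\]
\end{theorem}

\begin{remark}
The proof is in Appendix \ref{pf:weighted}. The measurement used in each round is the recovery measurement of \cite{jhl}, which is built on \cite{jrsww}. Two features of the theorem matter below. The number of copies does not depend on the number of effects, and rare events are estimated with correspondingly small error.
\end{remark}

\subsection{Extraction of Information}\label{ss:extract}

Suppose that the states commute. The chain rule then shows that after a suitable number of observations, at most $n$, one more carries at most $I(Q;X)/n$ nats about $Q$. This observation underlies the risk bounds of \cite{yangbarron} and the pinning lemma of \cite{montanari}. The quantum chain rule gives the same conclusion only if the earlier copies are kept in a quantum memory. The next theorem replaces that memory by a classical record.

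\begin{theorem}[Extraction]\label{thm:extract}
For every ensemble $X$, every label $Q$ and every real $n\ge1$, there is a measurement on at most $CnLM^8$ copies whose outcome $Y$ satisfies
\[
\chi(Q\,|\,Y)\le\frac{I(Q;X)+1}{2n}.
\]
\end{theorem}

\begin{remark}
The ensemble may be arbitrarily rich, since only $I(Q;X)$ enters. The proof, in Appendix \ref{pf:extract}, compares measurements on blocks of about $2,4,8,\dots$ copies. It shows that at one of these block sizes the information gained per copy is nearly $\chi(Q)$, up to a small remainder.
\end{remark}

\subsection{Minimax Risk of Convex Problems}\label{ss:main}

\begin{theorem}[Minimax Risk]\label{thm:main}
Let $K\subset\St$ be nonempty, compact and convex, and let $\|\cdot\|$ be any seminorm on the Hermitian matrices.
\begin{itemize}
\item[i)] For every real $n\ge1$, some estimator on at most $CnLM^{10}$ copies has risk at most $CM^2r_n$ at every $\rho\in K$.
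\item[ii)] For every integer $n\ge1$, we have $r_n\le R_n\le CLM^{12}\,r_n$.
\end{itemize}
\end{theorem}

\begin{remark}[Discussion of Assumptions]
We impose no condition on the ranks or spectra of the states, and no relation between the seminorm and the trace norm. Convexity is used to keep conditional means inside $K$ and to shrink an ensemble towards its mean. The dimension enters through a single factor $L$, and otherwise only through $\log\log d$. We have not optimized the power of $M$. The estimator is obtained from Lemma \ref{lem:minimax}, and we make no claim about its computational cost.
\end{remark}

\begin{remark}
The proof, in Appendix \ref{pf:main}, alternates two steps. Theorem \ref{thm:extract} turns a label with few bits into a label with little Holevo information. The definition of $r_n$ turns the latter into a new label with half as many bits, at a cost of order $r_n$. Replacing a learning target by a compressed one is an idea from the rate-distortion analysis of bandits (\cite{russo}).
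\end{remark}

\subsection{Local Entropy}\label{ss:local}

Let $B(\sigma,t)=\{\rho\in K:D(\rho\|\sigma)\le t\}$, and let $e_k$ denote entropy numbers in the seminorm (Definition \ref{def:ent}). Put
\[
\varepsilon_n=\sup_{\sigma\in K}\ \sup_{k>0}\ e_k\big(B(\sigma,k/n)\big).
\]

\begin{theorem}[Local Entropy]\label{thm:local}
For all $n>0$, we have $c\,\varepsilon_n\le r_n\le C\varepsilon_n$. Hence $c\,\varepsilon_n\le R_n\le CLM^{12}\varepsilon_n$ for all integers $n\ge1$.
\end{theorem}
\begin{proof}
For $k\le4$, Lemma \ref{lem:scale} places $B(\sigma,k/n)$ within $Cr_n$ of $\sigma$. For $k>4$ and $0<\varepsilon<e_k(B(\sigma,k/n))$, the ball contains more than $e^k$ points at mutual distances above $\varepsilon$. Their uniform ensemble has $\chi(X)\le k/n$. If $I(X;U)\le k/4$, Fano's inequality shows that the point nearest to $U$ differs from $\rho_X$ with probability at least $1/2$. Hence $\varepsilon/4\le r_{n/4}\le4r_n$, by Lemma \ref{lem:scale}. This proves $\varepsilon_n\lesssim r_n$.

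For the converse, take $k=1/2$, which allows only one covering ball. It shows that $B(\sigma,1/(2n))$ has diameter at most $2\varepsilon_n$. By convexity,
\[
\|\rho-\sigma\|\le2\varepsilon_n\big(1+2nD(\rho\|\sigma)\big)\qquad\text{whenever }D(\rho\|\sigma)<\infty .
\]
Consider an ensemble with mean $\sigma$. If $n\chi(X)\le1$, then $U=\sigma$ has error at most $6\varepsilon_n$. Otherwise let $k(X)=\max\{1,\lceil nD(\rho_X\|\sigma)\rceil\}$. Cover each $B(\sigma,k/n)$ by at most $e^k$ balls of radius arbitrarily close to $\varepsilon_n$. Let $U$ be the center of a ball containing $\rho_X$ in the cover with $k=k(X)$. The entropy of $k(X)$ is at most $\E k(X)\log2$, so $I(X;U)\le2\,\E k(X)\le4n\chi(X)$. Thus $r_{4n}\le6\varepsilon_n$, and $r_n\le4r_{4n}\le24\varepsilon_n$.
\end{proof}

\section{Application to Examples}\label{sec:app}

\subsection{Shadow Tomography}

In the setting of Section \ref{ex:shadow}, relative entropy balls can be replaced by two simpler bodies. One is $\St$ itself. The other is the ellipsoid
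\[
\mathcal E_\sigma=\big\{\sqrt\sigma W^*+W\sqrt\sigma\ :\ \|W\|_2\le1,\ \operatorname{Re}\Tr\sqrt\sigma W^*=0\big\}.
\]
With entropy numbers taken in the seminorm $\sup_{f\in\mathcal F}|\Tr fH|$, define
\[
b_n=\sup_{1/2\le k\le n}\Big\{\sqrt{\frac kn}\ \sup_{\sigma\in\St}e_k(\mathcal E_\sigma)+\frac kn\,e_k(\St)\Big\}.
\]

\begin{proposition}\label{prop:shadow}
For every bounded set $\mathcal F$ of observables and every integer $n\ge1$,
\[
c\,b_n/L\ \le\ R_n\ \le\ CLM^{12}\,b_n .
\]
\end{proposition}
\begin{proof}
By Theorem \ref{thm:local}, it suffices to prove $\varepsilon_n\le2b_n$ and $b_n\lesssim L\varepsilon_n$.

Let $\rho\in B(\sigma,t)$ and $F=\|\sqrt\rho\sqrt\sigma\|_1$. Since $D(\rho\|\sigma)\ge-2\log F$, we have $s^2:=1-F^2\le t$. By polar decomposition, $\rho=\Omega\Omega^*$ with $\Omega=F\sqrt\sigma+sW$, where $W$ is a unit vector orthogonal to $\sqrt\sigma$. Therefore
\[
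\rho-\sigma=Fs\big(\sqrt\sigma W^*+W\sqrt\sigma\big)+s^2(WW^*-\sigma)\ \in\ \sqrt t\,\mathcal E_\sigma+t(\St-\sigma).
\]
For $1\le k\le n$, cover each summand by at most $e^{k/2}$ balls. This gives $e_k(B(\sigma,k/n))\le2b_n$. For $k<1$, use $B(\sigma,k/n)\subset B(\sigma,1/n)$ and a single ball for each summand. For $k>n$, use $e_k(\St)\le e_n(\St)\le b_n$.

Conversely, let $0<k\le n$ and $t=k/(nL)$. By convexity, $(1-t)I/d+t\St\subset B(I/d,k/n)$. Hence
\begin{equation}\label{eq:poisson}
(k/n)\,e_k(\St)\le L\varepsilon_n .
\end{equation}
Now let $1/2\le k\le n$, $s^2=c_0k/(nL)$ and $\kappa=\sqrt{1-s^2}$, where $c_0$ is a small constant. For $W$ as in the definition of $\mathcal E_\sigma$, consider the state
\[
\rho_W=(\kappa\sqrt\sigma+sW)(\kappa\sqrt\sigma+sW)^*+s^2(1-\|W\|_2^2)\sigma .
\]
For any effect $P$, the triangle inequality gives $|\sqrt{\Tr P\rho_W}-\kappa\sqrt{\Tr P\sigma}|\le s$. Hence $\delta(\rho_W,\sigma)\le2s$, with $\delta$ as in Definition \ref{def:delta}. Apply Lemma \ref{lem:reverse} with $\eta=s^2$. If $c_0$ is small enough, all the $\rho_W$ lie in $B(\sigma_\eta,k/(2n))$. Expanding $\rho_W$ shows that $\kappa s\,\mathcal E_\sigma\subset\{\rho_W\}-\kappa^2\sigma-s^2\St$. By \eqref{eq:poisson} at $k/2$,
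\[
\kappa s\,e_k(\mathcal E_\sigma)\le\varepsilon_n+s^2e_{k/2}(\St)\lesssim\varepsilon_n .
\]
Thus $\sqrt{k/n}\,e_k(\mathcal E_\sigma)\lesssim\sqrt L\,\varepsilon_n$.
\end{proof}

\begin{remark}
The two terms of $b_n$ play the roles of the variance and range terms in Bernstein's inequality. The proof also identifies the hard instances. Up to polylogarithmic factors, it suffices to consider packings of two kinds: small rotations of a purification of one state, and small admixtures of arbitrary states to $I/d$. Unlike the bounds of \cite{cgz}, the result has no precision threshold and holds against all collective measurements.
\end{remark}

\subsection{Linear Functionals under Convex Constraints}

Define the modulus $\omega(t)=\sup\{\|\rho-\sigma\|:\rho,\sigma\in K,\ D(\rho\|\sigma)\le t\}$.

\begin{proposition}
If the seminorm has rank $s\ge1$, then $c\,\omega(1/n)\le R_n\le CLM^{12}\,\omega(s/n)$.
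\end{proposition}
\begin{proof}
The lower bound follows from Lemma \ref{lem:scale}. By convexity, $B(\sigma,k/n)$ lies within distance $\max\{1,k/s\}\,\omega(s/n)$ of $\sigma$. By the usual volume argument, the unit ball of the seminorm has $e_k\le3e^{-k/s}$. Hence $\varepsilon_n\le3\,\omega(s/n)$, and Theorem \ref{thm:local} applies.
\end{proof}

\begin{remark}
If $\|\cdot\|\le\|\cdot\|_1$, Pinsker's inequality gives $\omega(t)\le\sqrt{2t}$. The risk is then at most $\sqrt{s/n}$ up to polylogarithmic factors. Constraints lower it to the extent that they lower $\omega$.
\end{remark}

\subsection{Estimation through a Noisy Channel}

\begin{proposition}
Let $\mathcal N$ be a channel with output dimension $d$ that is injective as a linear map. Let $R_n^{\mathcal N}$ be the minimax risk of estimating $\rho\in K$ from $n$ copies of $\mathcal N(\rho)$, and put
\[
\varepsilon_n^{\mathcal N}=\sup_{\sigma\in K}\ \sup_{k>0}\ e_k\big(\{\rho\in K: D(\mathcal N(\rho)\|\mathcal N(\sigma))\le k/n\}\big).
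\]
Then $c\,\varepsilon_n^{\mathcal N}\le R_n^{\mathcal N}\le CLM^{12}\varepsilon_n^{\mathcal N}$.
\end{proposition}
\begin{proof}
Let $\mathcal M$ be a linear left inverse of $\mathcal N$ on Hermitian matrices. Apply Theorem \ref{thm:local} to the convex set $\mathcal N(K)$ and the seminorm $H\mapsto\|\mathcal M(H)\|$.
\end{proof}

For a known channel and unrestricted measurements, the loss of relative entropy therefore accounts for the entire cost of the noise, up to polylogarithmic factors.

\section{Conclusion}

For convex families of states and seminorm losses, the minimax risk is determined by single-copy information quantities, up to polylogarithmic factors in the dimension and the sample size. The incompatibility of measurements can cost no more than these factors. In particular, every set of observables has a hard ensemble of one of two explicit kinds. Our bounds depend on the dimension, so they leave open whether $O(\log m/\varepsilon^2)$ copies suffice for shadow tomography in every dimension. The smallest possible logarithmic factor in Theorem \ref{thm:main} also remains open.

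\begin{thebibliography}{99}\small
\bibitem[Aaronson(2018)]{aaronson} S. Aaronson. Shadow tomography of quantum states. \emph{STOC}, 2018.
\bibitem[Aaronson et al.(2018)]{online} S. Aaronson, X. Chen, E. Hazan, S. Kale and A. Nayak. Online learning of quantum states. \emph{NeurIPS}, 2018.
\bibitem[Birg\'e(1983)]{birge} L. Birg\'e. Approximation dans les espaces m\'etriques et th\'eorie de l'estimation. \emph{Z. Wahrsch. Verw. Gebiete} 65, 1983.
\bibitem[Chen, Gong and Zhou(2026)]{cgz} S. Chen, W. Gong and S. Zhou. Instance-optimal high-precision shadow tomography with few-copy measurements: a metrological approach. arXiv:2602.04952.
\bibitem[Chen, O'Donnell, Pelecanos and Wright(2026)]{copw} S. Chen, R. O'Donnell, A. Pelecanos and J. Wright. Online shadow tomography matching the classical bounds. arXiv:2607.29686.
\bibitem[DiVincenzo et al.(2004)]{locking} D. DiVincenzo, M. Horodecki, D. Leung, J. Smolin and B. Terhal. Locking classical correlations in quantum states. \emph{Phys. Rev. Lett.} 92, 2004.
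\bibitem[Donoho and Liu(1991)]{donoholiu} D. Donoho and R. Liu. Geometrizing rates of convergence, II. \emph{Ann. Statist.} 19, 1991.
\bibitem[Flammia and O'Donnell(2024)]{fo} S. Flammia and R. O'Donnell. Quantum chi-squared tomography and mutual information testing. \emph{Quantum} 8, 2024.
\bibitem[Frenkel(2023)]{frenkel} P. Frenkel. Integral formula for quantum relative entropy implies data processing inequality. \emph{Quantum} 7, 2023.
\bibitem[Grewal et al.(2026)]{gpstw} S. Grewal, A. Pelecanos, J. Spilecki, E. Tang and J. Wright. Pretty good shadow tomography. arXiv:2610.06781.
\bibitem[Haah et al.(2017)]{haah} J. Haah, A. Harrow, Z. Ji, X. Wu and N. Yu. Sample-optimal tomography of quantum states. \emph{IEEE Trans. Inf. Theory} 63, 2017.
\bibitem[Harrow and Winter(2012)]{hw} A. Harrow and A. Winter. How many copies are needed for state discrimination? \emph{IEEE Trans. Inf. Theory} 58, 2012.
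\bibitem[Hirche and Tomamichel(2024)]{ht} C. Hirche and M. Tomamichel. Quantum R\'enyi and $f$-divergences from integral representations. \emph{Comm. Math. Phys.} 405, 2024.
\bibitem[Holevo(1973)]{holevo} A. Holevo. Bounds for the quantity of information transmitted by a quantum communication channel. \emph{Probl. Inf. Transm.} 9, 1973.
\bibitem[Jeronimo et al.(2026)]{jhl} F. G. Jeronimo, Q. Huang and L. Liu. Dimension-free polylogarithmic quantum shadow tomography. arXiv:2608.06345.
\bibitem[Junge et al.(2018)]{jrsww} M. Junge, R. Renner, D. Sutter, M. Wilde and A. Winter. Universal recovery maps and approximate sufficiency of quantum relative entropy. \emph{Ann. Henri Poincar\'e} 19, 2018.
\bibitem[Le Cam(1973)]{lecam} L. Le Cam. Convergence of estimates under dimensionality restrictions. \emph{Ann. Statist.} 1, 1973.
\bibitem[McAllester(1999)]{mcallester} D. McAllester. PAC-Bayesian model averaging. \emph{COLT}, 1999.
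\bibitem[Montanari(2008)]{montanari} A. Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} 19, 2008.
\bibitem[Neykov(2022)]{neykov} M. Neykov. On the minimax rate of the Gaussian sequence model under bounded convex constraints. arXiv:2201.07329.
\bibitem[O'Donnell and Wright(2016)]{ow} R. O'Donnell and J. Wright. Efficient quantum tomography. \emph{STOC}, 2016.
\bibitem[Quek et al.(2024)]{quek} Y. Quek, D. Stilck Fran\c ca, S. Khatri, J. Meyer and J. Eisert. Exponentially tighter bounds on limitations of quantum error mitigation. \emph{Nature Physics} 20, 2024.
\bibitem[Russo and Van Roy(2022)]{russo} D. Russo and B. Van Roy. Satisficing in time-sensitive bandit learning. \emph{Math. Oper. Res.} 47, 2022.
\bibitem[Shrotriya and Neykov(2022)]{shrotriya} S. Shrotriya and M. Neykov. Revisiting Le Cam's equation: exact minimax rates over convex density classes. arXiv:2210.11436.
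\bibitem[Takagi et al.(2023)]{takagi} R. Takagi, H. Tajima and M. Gu. Universal sampling lower bounds for quantum error mitigation. \emph{Phys. Rev. Lett.} 131, 2023.
\bibitem[Yang and Barron(1999)]{yangbarron} Y. Yang and A. Barron. Information-theoretic determination of minimax rates of convergence. \emph{Ann. Statist.} 27, 1999.
\end{thebibliography}

\appendix

\section{Definitions}

\begin{definition}[Entropy Numbers]\label{def:ent}
For a set $A$ of Hermitian matrices and real $k>0$, let $e_k(A)$ be the infimum of all $\varepsilon$ such that at most $e^k$ balls of $\|\cdot\|$-radius $\varepsilon$ cover $A$. The centers are arbitrary Hermitian matrices. Note that $e_{k+k'}(A+A')\le e_k(A)+e_{k'}(A')$.
\end{definition}

\begin{definition}[Binary Hellinger Distance]\label{def:delta}
For states $\rho,\sigma$, let
\[
\delta(\rho,\sigma)=\max_{0\le P\le I}\big|\sqrt{\Tr P\rho}-\sqrt{\Tr P\sigma}\big| .
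\]
This is a metric, and $\delta(\rho,\sigma)^2\le\frac12\|\rho-\sigma\|_1$.
\end{definition}

\section{Supporting Lemmas}

\begin{lemma}[Rescaling and Two Points]\label{lem:scale}
The function $n\mapsto r_n$ is nonincreasing, and $r_{n/t}\le t\,r_n$ for $t\ge1$. For all $\tau,\sigma\in K$,
\[
\|\tau-\sigma\|\le8r_n\big(1+4n\min\{D(\tau\|\sigma),2\}\big).
\]
\end{lemma}
\begin{proof}
Monotonicity is clear. Given an ensemble with mean $\bar\rho$, replace $\rho_X$ by $\bar\rho+(\rho_X-\bar\rho)/t\in K$. By convexity of $D$, this divides the Holevo information by at least $t$. It divides the smallest error achievable with a given $I(X;U)$ by exactly $t$. Hence $r_{n/t}\le t\,r_n$.

For $\tau\ne\sigma$, the uniform ensemble on $\{\tau,\sigma\}$ has $0<\chi\le\min\{D(\tau\|\sigma)/2,1\}$. Let $m=1/(8\chi)$. If $I(X;U)\le m\chi=1/8$, Pinsker's inequality shows that any guess of $X$ from $U$ fails with probability at least $1/4$. Guessing the state nearer to $U$ gives $\E\|U-\rho_X\|\ge\|\tau-\sigma\|/8$. Thus $\|\tau-\sigma\|\le8r_m\le8\max\{1,n/m\}\,r_n$.
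\end{proof}

The next lemma is a variant of an inequality of \cite{fo}, with $\delta$ in place of the quantum Hellinger distance.

\begin{lemma}[Relative Entropy from One Effect]\label{lem:reverse}
Let $0<\eta\le1/2$ and $\sigma_\eta=(1-\eta)\sigma+\eta I/d$. Then
\[
D(\rho\|\sigma_\eta)\lesssim\big(\delta(\rho,\sigma)^2+\eta\big)\log(d/\eta).
\]
\end{lemma}
\begin{proof}
Let $E_\gamma(\rho\|\sigma)=\max_{0\le P\le I}\Tr P(\rho-\gamma\sigma)$. The formula of \cite{frenkel}, in the form of \citet[Corollary 2.3]{ht}, states that
\[
D(\rho\|\sigma_\eta)=\int_1^\infty\Big(\frac{E_\gamma(\rho\|\sigma_\eta)}{\gamma}+\frac{E_\gamma(\sigma_\eta\|\rho)}{\gamma^2}\Big)\,d\gamma .
\]
Put $h=\delta(\rho,\sigma)+\sqrt\eta\ge\delta(\rho,\sigma_\eta)$. If $x,y\in[0,1]$ and $\sqrt x\le\sqrt y+h$, then for $\gamma>1$
\[
x-\gamma y\le\min\{2h,\ h^2\gamma/(\gamma-1)\}.
\]
This bounds both numerators. The first numerator vanishes for $\gamma\ge d/\eta$. Splitting the integral at $1+\sqrt\eta$ bounds it by
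$4h\sqrt\eta+h^2\log(d\eta^{-3/2})+h^2\log(1+\eta^{-1/2})$.
\end{proof}

The following measurement, and its analysis through recoverability, are due to \cite{jhl}. We include a proof of the variance-sensitive form that we need.

\begin{lemma}[Recovery Measurement]\label{lem:recovery}
Let $Z$ be a label with conditional law $\nu_x$ given $X=x$, and let $m\ge1$ be an integer. Put $h^2=I(Z;X)/m$. There is a measurement on fewer than $m$ copies, with an outcome $X'$ distributed as $X$, that has the following property. If $Z'$ is drawn from $\nu_{X'}$, then for all Hermitian matrices $(B_z)$,
\[
\big|\E\Tr B_Z\rho_X-\E\Tr B_{Z'}\rho_X\big|\le2h\sqrt{\E\Tr B_Z^2\rho_X}+h^2\max_z\|B_z\|_{\rm op}.
\]
\end{lemma}
\begin{proof}
Write $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$ and $\beta_0(t)=\frac\pi2(\cosh\pi t+1)^{-1}$, a probability density on $\mathbb R$. \cite{jrsww} prove that every tripartite state satisfies
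\[
I(A;C|B)\ge-2\log F\big(\omega_{ABC},\mathcal R(\omega_{AB})\big),
\]
where, with inverses taken on the support,
\[
\mathcal R(\cdot)=\int\beta_0(t)\ \omega_{BC}^{\frac{1+it}2}\Big(\omega_B^{-\frac{1+it}2}(\cdot)\,\omega_B^{-\frac{1-it}2}\otimes I_C\Big)\omega_{BC}^{\frac{1-it}2}\,dt .
\]
Let $A_1,\dots,A_m$ be copies of $\rho_X$. By the chain rule and data processing, some $j<m$ has $I(Z;A_{j+1}|A_1\dots A_j)\le h^2$. Apply the inequality above with $A=A_{j+1}$, $B=A_1\dots A_j$ and $C=Z$.

Let $\pi$ be the law of $X$, so that $\omega_B=\sum_x\pi_x\rho_x^{\otimes j}$. The operators
\[
G_x=\pi_x\int\beta_0(t)\ \omega_B^{-\frac{1-it}2}\rho_x^{\otimes j}\,\omega_B^{-\frac{1+it}2}\,dt
\]
form a measurement on the support of $\omega_B$. Its outcome $X'$ has law $\pi$, because $\Tr G_x\omega_B=\pi_x$. Since $\omega_{BC}=\sum_{x,z}\pi_x\nu_x(z)\rho_x^{\otimes j}\otimes|z\rangle\langle z|$, applying $\mathcal R$ and discarding $B$ is the same as measuring $X'$ and drawing $Z'$. The joint states of $(Z,A_{j+1})$ and $(Z',A_{j+1})$ therefore have fidelity at least $e^{-h^2/2}$.

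Measure $\sum_z|z\rangle\langle z|\otimes B_z$ in these two states. Let $p,p'$ be the laws of the resulting eigenvalue $v$. Monotonicity of fidelity gives $\sum(\sqrt p-\sqrt{p'})^2\le2(1-e^{-h^2/2})\le h^2$. Finally,
\[
\Big|\sum v\,(p-p')\Big|\le\sum|v|\,\big|\sqrt p-\sqrt{p'}\big|\,\Big(2\sqrt p+\big|\sqrt p-\sqrt{p'}\big|\Big),
\]
and the Cauchy--Schwarz inequality gives the claim.
\end{proof}

\section{Proofs}

\subsection{Theorem \ref{thm:weighted}}\label{pf:weighted}

\emph{Step 1: an adversarial form of the loss.} Let $c_0$ be a small constant, to be fixed in Step 3. Let $i_0$ be the least integer with $\theta:=4^{-i_0}\le c_0/b$, and let $\mathcal A=\{0\}\cup\{\pm2^{-i}:0\le i\le i_0\}$. For $x,y\in[0,1]$, put
\[
g(a;x,y)=2a(x-y)-a^2(x+y).
\]
If $a$ maximizes $g(\cdot\,;x,y)$ over $\mathcal A$, then
\begin{equation}\label{eq:grid}
(\sqrt x-\sqrt y)^2\le\tfrac43\,g(a;x,y)+2\theta,\qquad a^2y\le2\,g(a;x,y)+2\theta .
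\end{equation}
To see this, assume $x+y>0$ and let $a_*=(x-y)/(x+y)$. Then $g=(x+y)(2aa_*-a^2)$ and $(\sqrt x-\sqrt y)^2\le(x+y)a_*^2$. The maximum of $g$ is nonnegative, since $0\in\mathcal A$. If $|a_*|<2^{-i_0}$, the first inequality is immediate. Otherwise some grid point lies between $a_*/2$ and $a_*$, and there $g\ge\frac34(x+y)a_*^2$. The second inequality is immediate if $|a|\le2^{-i_0}$. Otherwise $a/2\in\mathcal A$, and $g(a)\ge g(a/2)$ gives $aa_*\ge\frac34a^2$. Hence $g(a)\ge(x+y)a^2/2$.

Let $\mathcal V$ be the compact convex set of laws $\nu$ of a pair $(q,a)$, with $a\in\mathcal A$, whose $q$-marginal has divergence at most $1$ from $w$. Define
\[
\ell(\tau,\rho)=\max_{\nu\in\mathcal V}\ \E_\nu\, g\big(a;p_q(\tau),p_q(\rho)\big).
\]
This function is continuous, jointly convex and nonnegative, and $\ell(\rho,\rho)=0$. Given any law $\mu\ll w$ of $q$, let $s=1/(1+\KL(\mu\|w))$. The mixture $(1-s)w+s\mu$ has divergence at most $1$ from $w$, and it dominates $s\mu$. So \eqref{eq:grid} gives
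\begin{equation}\label{eq:compare}
\ell_w\le\tfrac43\,\ell+2\theta .
\end{equation}

\emph{Step 2: the Jensen gap.} Fix an ensemble, and let $V=V_{\sigma,\lambda}$ with $\mathcal C=\St$. For each $x$, the function
\[
(\tau,\nu)\mapsto\E_\nu\, g\big(a;p_q(\tau),p_q(\rho_x)\big)+D(\tau\|\sigma)/\lambda
\]
is continuous, convex in $\tau$ and linear in $\nu$, for $\tau$ supported in the support of $\sigma$. It therefore has a saddle point $(\tau_x,\nu_x)$. Freezing the adversary at $\nu_x$ gives the affine function
\[
u_x(\rho)=\min_\tau\big\{\E_{\nu_x}g\big(a;p_q(\tau),p_q(\rho)\big)+D(\tau\|\sigma)/\lambda\big\}=c_x+\E_{\nu_x}\Tr B_{q,a}\,\rho ,
\]
where $B_{q,a}=-(2a+a^2)P_q$. It satisfies $u_x\le V$ and $u_x(\rho_x)=V(\rho_x)$.

Apply Lemma \ref{lem:recovery} to the label $Z=(q,a)$ drawn from $\nu_X$. We have $I(Z;X)\le1+\log|\mathcal A|$ and $\|B_Z\|_{\rm op}\le3$. Since $\nu_x$ is a best response to $\tau_x$, it charges only pairs in which $a$ maximizes $g$. So \eqref{eq:grid} gives
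\[
\E\Tr B_Z^2\rho_X\le9\,\E[a^2p_q(\rho_X)]\le18\big(\E\,\ell(\tau_X,\rho_X)+\theta\big)\le18\big(\E V(\rho_X)+\theta\big).
\]
Next, $\E V(\E[\rho_X|X'])\ge\E u_{X'}(\rho_X)$, and $\E c_X=\E c_{X'}$. Hence, for any $T\ge1$, the Jensen gap after observing $X'$ is at most
\begin{align*}
\E u_X(\rho_X)-\E u_{X'}(\rho_X)&\le2h\sqrt{18(\E V(\rho_X)+\theta)}+3h^2\\
&\le\frac{\E V(\rho_X)+\theta}{T}+21\,Th^2 ,
\end{align*}
where $h^2\le(1+\log|\mathcal A|)/m$.

\emph{Step 3: iteration.} Choose
\[
\lambda_0=b\log(2d)/c_0,\qquad T=\lceil\log_2(\lambda_0b/c_0)\rceil,\qquad m=\lceil bT^2(1+\log|\mathcal A|)/c_0\rceil .
\]
Lemma \ref{lem:halving} applies with $\alpha=1/T$ and $\beta=\theta/T+21c_0/(bT)$, so that $\Phi\le45e^2c_0/b$. It yields $\E\,\ell(\tau,\rho_X)\le\Phi$ and $\E D(\tau\|\widehat\sigma)\le c_0\Phi/b$. By Pinsker's inequality,
\[
\ell_w(\widehat\sigma,\tau)\le\tfrac12\|\widehat\sigma-\tau\|_1\le\sqrt{D(\tau\|\widehat\sigma)/2}.
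\]
Together with \eqref{eq:compare} and the triangle inequality for $\sqrt{\ell_w}$, this gives $\E\,\ell_w(\widehat\sigma,\rho_X)\le Cc_0/b$. Fix $c_0$ so that this is at most $1/(100b)$. The number of copies used is at most $Tm\lesssim b\,(1+\log(b\log2d))^4$.

By Lemma \ref{lem:minimax}, one estimator has $\E\,\ell_w\le1/(90b)$ at every state. In the pseudometric $\sqrt{\ell_w}$, it is within $1/(3\sqrt b)$ of $\rho$ with probability at least $9/10$. Repeat it $O(\log(1/\eta))$ times, and return an output that is within $2/(3\sqrt b)$ of more than half of all outputs, if there is one. Except with probability $\eta$, more than half of the outputs are within $1/(3\sqrt b)$ of $\rho$. In that case such an output exists and is within $1/\sqrt b$ of $\rho$. \qed

\subsection{Theorem \ref{thm:extract}}\label{pf:extract}

\begin{lemma}[One Step]\label{lem:step}
Let $N=2^J$ with $J\ge1$, and let $\Lambda=CJ(1+\log(N\log2d))^4$. For every ensemble and label there are measurements $Y_1,\dots,Y_J$, with $Y_j$ using at most $\Lambda2^j$ copies, such that
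\[
\chi(Q)\lesssim J^2\log(dN)\Big(\sum_{j=1}^J2^{-j}I(Q;Y_j)+\frac{I(Q;X)+1}{N}\Big).
\]
\end{lemma}
\begin{proof}
Let $w$ be the law of $Q$, restricted to its support. Put $\zeta_q=\E[\rho_X|Q=q]$, $\sigma=\E\rho_X$ and $\eta=N^{-2}$. For each $q$, choose an effect $P_q$ attaining $\delta(\zeta_q,\sigma)$.

\emph{Step 1: a chain of posterior means.} For $1\le j\le J$, let $\widehat\tau_j$ be the estimator of Theorem \ref{thm:weighted} with $b=2^j$ and failure probability $\eta^2$, each run on its own copies. Let $Y_j=(\widehat\tau_1,\dots,\widehat\tau_j)$, which uses at most $\Lambda2^j$ copies. Let $Y_0$ be trivial and $Y_{J+1}=(Y_J,X)$, so that $I(Q;Y_{J+1})=I(Q;X)$. Put $\sigma_j=\E[\rho_X|Y_j]$. Thus $\sigma_0=\sigma$ and $\sigma_{J+1}=\rho_X$.

For $1\le j\le J$, convexity and $\ell_w\le1$ give
\[
\ell_w(\widehat\tau_j,\sigma_j)\le2^{-j}+\mathbb P(\widehat\tau_j\text{ fails}\,|\,Y_j).
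\]
By Markov's inequality, the last term is at most $\eta\le2^{-j}$ except with probability $\eta$. The triangle inequality then gives $\ell_w(\sigma_j,\rho_X)\le6\cdot2^{-j}$ except with probability $2\eta$. This bound holds trivially for $j=0$ and $j=J+1$. Hence, for $0\le j\le J$,
\begin{equation}\label{eq:close}
\mathbb P\big(\ell_w(\sigma_j,\sigma_{j+1})>18\cdot2^{-j}\big)\le4\eta .
\end{equation}

\emph{Step 2: telescoping.} Let $x_j(q)=\E[p_q(\sigma_j)|Q=q]$, so that $x_0(q)=p_q(\sigma)$ and $x_{J+1}(q)=p_q(\zeta_q)$. Fix $0\le j\le J$. Let $\E'$ denote expectation over the marginal law of $Y_{j+1}$, with $q$ held fixed. Define
\[
\xi_q=\frac{\mathbb P(Q=q|Y_{j+1})}{w_q},\qquad v_q=\Big(\sqrt{p_q(\sigma_{j+1})}-\sqrt{p_q(\sigma_j)}\Big)^2,\qquad\varphi(\xi)=\frac{(\xi-1)^2}{\xi+1},
\]
and let $\Delta_j(q)=\E'[\varphi(\xi_q)v_q]$. Since $\E'\sigma_{j+1}=\E'\sigma_j=\sigma$, we have
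\[
x_{j+1}(q)-x_j(q)=\E'\big[(\xi_q-1)\big(p_q(\sigma_{j+1})-p_q(\sigma_j)\big)\big].
\]
We now drop $q$ from $x_j$ and $\Delta_j$. The Cauchy--Schwarz inequality gives
\begin{align*}
(x_{j+1}-x_j)^2&\le\Delta_j\cdot2\,\E'\big[(\xi_q+1)\big(p_q(\sigma_{j+1})+p_q(\sigma_j)\big)\big]\\
&=2\Delta_j\,(x_{j+1}+x_j+2x_0).
\end{align*}
Let $z=\max_j|x_j-x_0|$. The right side is at most $4\Delta_j(2x_0+z)$. Summing the increments gives $z\le2\sqrt{2x_0+z}\sum_j\sqrt{\Delta_j}$.

For $x\ge0$ we have $x+x_0\ge(2x_0+|x-x_0|)/3$, and $t\mapsto t^2/(2x_0+t)$ is increasing. Therefore, unless $z=0$,
\begin{equation}\label{eq:tele}
\delta(\zeta_q,\sigma)^2=\big(\sqrt{x_{J+1}}-\sqrt{x_0}\big)^2\le\frac{3z^2}{2x_0+z}\le12(J+1)\sum_{j=0}^J\Delta_j(q).
\end{equation}
If $z=0$, the outer inequality is trivial.

\emph{Step 3: each increment is paid for by information.} Fix $j$ and the value of $Y_{j+1}$. Write $\varphi_q=\varphi(\xi_q)$ and $t=\sum_qw_q\varphi_q\le2$. If $t>0$, take $\nu_q=w_q\varphi_q/t$ in \eqref{eq:lw}, and use $t-t\log t\le t\log(1/\eta)+\eta$. This gives
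\[
\sum_qw_q\varphi_qv_q\le\ell_w(\sigma_j,\sigma_{j+1})\Big(\sum_qw_q\varphi_q\log\frac{\varphi_q}{\eta}+\eta\Big),
\]
which also holds if $t=0$.

Let $\psi(\xi)=\xi\log\xi-\xi+1$. Then $\varphi(\xi)\le2(\sqrt\xi-1)^2\le2\psi(\xi)$. We also have $\varphi\log\varphi\le3\psi(\xi)$ for $\varphi=\varphi(\xi)$. Indeed, this is clear if $\varphi\le1$. Otherwise $1<\varphi\le\xi$, and $\varphi\log\varphi\le\psi(\varphi)+\varphi\le\psi(\xi)+2\psi(\xi)$. Hence the bracket above is at most
\[
\big(3+2\log(1/\eta)\big)\sum_qw_q\psi(\xi_q)+\eta .
\]
The sum $\sum_qw_q\psi(\xi_q)$ is the divergence of the posterior of $Q$ from $w$, so its expectation is $I(Q;Y_{j+1})$. On the exceptional event in \eqref{eq:close}, we use $\sum_qw_q\varphi_qv_q\le2$ instead. Altogether,
\[
\sum_qw_q\Delta_j(q)\lesssim J\,2^{-j}I(Q;Y_{j+1})+\eta .
\]
Inserting this into \eqref{eq:tele},
\[
\E\,\delta(\zeta_Q,\sigma)^2\lesssim J^2\Big(\sum_{j=1}^J2^{-j}I(Q;Y_j)+\frac{I(Q;X)}N+\eta\Big).
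\]
Since $\chi(Q)\le\E D(\zeta_Q\|\sigma_\eta)$, Lemma \ref{lem:reverse} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extract}]
Let $N=2^J$ satisfy $C_1nLM^2\le N<2C_1nLM^2$, where $C_1$ is a large constant. Run $N$ steps. In each step, independently draw $j\in\{1,\dots,J\}$ with probability $2^{-j}$, and do nothing with the remaining probability. If $j$ is drawn, perform the measurement $Y_j$ that Lemma \ref{lem:step} provides for the current posterior law of $(X,Q)$. The expected number of copies is at most $N\Lambda J$.

Let $H_s$ be the record after $s$ steps, including the draws. It is independent of $Q$ given $X$. Hence $I(Q;X|H_s)\le I(Q;X)$, and the chain rule gives
\[
\sum_{s=0}^{N-1}\sum_{j=1}^J2^{-j}I(Q;Y_j|H_s)=I(Q;H_N)\le I(Q;X).
\]
Here $Y_j$ denotes the measurement designed for the posterior given $H_s$. Averaging Lemma \ref{lem:step} over $H_s$ and over $s$, we get
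\[
\frac1N\sum_{s=0}^{N-1}\chi(Q|H_s)\lesssim J^2\log(dN)\,\frac{I(Q;X)+1}{N}.
\]
We have $J\lesssim M+\log C_1$ and $\log(dN)\lesssim L+\log C_1$. So for a large enough absolute $C_1$, the left side is at most $(I(Q;X)+1)/(6n)$.

Stop at a uniformly random time $s$. This time and the draws are independent of $(X,Q)$, and they determine a bound on the number of copies. By Markov's inequality, we can fix their values so that this bound is at most $3N\Lambda J$ and the remaining Holevo information is at most three times its average. Finally, $\Lambda\lesssim M^5$, so that $3N\Lambda J\lesssim nLM^8$.
\end{proof}

\subsection{Theorem \ref{thm:main}}\label{pf:main}

If $r_n=0$, then $K$ has diameter zero by Lemma \ref{lem:scale}, and there is nothing to prove. Assume $r_n>0$, and let $S=\lceil\log_2(n\log2d)\rceil\lesssim M$.

\begin{lemma}[Jensen Gaps of Lipschitz Functions]\label{lem:lip}
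Let $V$ be a convex function on the Hermitian matrices with $|V(H)-V(H')|\le\|H-H'\|$. For every ensemble in $K$, some measurement on at most $CnLM^9$ copies leaves $V$ a Jensen gap of at most $(4S+72)\,r_n$.
\end{lemma}
\begin{proof}
Let $\mathcal U$ be the convex set of affine functions $u\le V$ with $|u(H)-u(H')|\le\|H-H'\|$. For each $x$, a subgradient of $V$ at $\rho_x$ gives $u_x\in\mathcal U$ with $u_x(\rho_x)=V(\rho_x)$.

We maintain a record $Y$, a label $Q$, and a random $u\in\mathcal U$ that is determined by $(Q,Y)$. Only $Y$ is observed. Initially $Y$ is trivial, $Q=X$ and $u=u_X$. One pass consists of two steps.

\emph{Compression.} Let $\zeta=\E[\rho_X|Q,Y]\in K$. For each value of $Y$, the label $Q$ and the states $\zeta$ form an ensemble in $K$, to which we apply \eqref{eq:rn}. This gives a finitely valued matrix $U$, drawn from a kernel that depends only on $(Q,Y)$, with
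\[
\E\|U-\zeta\|\le2r_n,\qquad I(U;X|Y)\le I(U;Q|Y)\le n\,\chi(Q|Y).
\]
Let $Q'=U$ and $u'=\E[u|U,Y]\in\mathcal U$. Since $\E[\rho_X|Q,Y,U]=\zeta$ and all the functions involved are affine,
\begin{align*}
\E u(\rho_X)=\E u(\zeta)&\le\E u(U)+2r_n=\E u'(U)+2r_n\\
&\le\E u'(\zeta)+4r_n=\E u'(\rho_X)+4r_n .
\end{align*}

\emph{Extraction.} For each value of $Y$, apply Theorem \ref{thm:extract} to the conditional law of $(X,Q')$. Append the outcome to $Y$, and call the result $Y'$. Then
\[
\chi(Q'|Y')\le\frac{I(Q';X|Y)+1}{2n}\le\frac{\chi(Q|Y)}2+\frac1{2n}.
\]
The next pass starts from $(Y',Q',u')$.

Initially $\chi(Q|Y)\le\log d$. After $S$ passes, which use at most $CnLM^9$ copies, we therefore have
\[
\chi(Q|Y)\le2/n,\qquad\E u(\rho_X)\ge\E V(\rho_X)-4Sr_n .
\]
Let $\bar\rho=\E[\rho_X|Y]$ and $\zeta=\E[\rho_X|Q,Y]$ for the final record and label. Lemma \ref{lem:scale} gives
\[
\E\|\zeta-\bar\rho\|\le8r_n\big(1+4n\,\chi(Q|Y)\big)\le72r_n .
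\]
Hence $\E u(\rho_X)=\E u(\zeta)\le\E u(\bar\rho)+72r_n\le\E V(\bar\rho)+72r_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
i) Take $\mathcal C=K$ and $\ell(\tau,\rho)=\|\tau-\rho\|$. Formula \eqref{eq:V} then defines a convex, $1$-Lipschitz function on all Hermitian matrices. By Lemma \ref{lem:lip}, the hypothesis of Lemma \ref{lem:halving} holds with $\alpha=0$, $\beta=(4S+72)r_n$ and $m\lesssim nLM^9$. Choose $\lambda_0=\log(2d)/r_n$ and $T=S$. Then $\Phi\le r_n+2S\beta\lesssim M^2r_n$, and
\[
\E\|\tau-\rho_X\|\le\Phi,\qquad\E D(\tau\|\widehat\sigma)\le\Phi/(nr_n).
\]
Both $\tau$ and $\widehat\sigma$ lie in $K$, so Lemma \ref{lem:scale} gives $\E\|\widehat\sigma-\tau\|\le8r_n+32\Phi$. Thus every ensemble in $K$ admits an estimator on at most $CnLM^{10}$ copies with average loss at most $CM^2r_n$. Lemma \ref{lem:minimax} gives the worst-case statement.

ii) For any ensemble and any estimator on $n$ copies, Holevo's theorem and subadditivity of entropy give $I(X;\widehat\rho)\le n\chi(X)$. Taking $U=\widehat\rho$ in \eqref{eq:rn} yields $r_n\le R_n$.

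For the upper bound, let $t=C_2LM^{10}$, where $C_2\ge1$ is the constant in the copy count of part i). If $n\ge t$, apply part i) with $n/t$ in place of $n$. Since $L$ and $M$ increase with $n$, this uses at most $n$ copies. Lemma \ref{lem:scale} then gives
\[
R_n\lesssim M^2r_{n/t}\le M^2t\,r_n .
\]
If $n<t$, a constant estimator and Lemma \ref{lem:scale} give $R_n\le8r_n(1+8n)\le72\,t\,r_n$.
\end{proof}

\end{document}
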